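\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{ex}[defin]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\jet}{\operatorname{jet}}

\begin{document}

\title{A hypertranscendence theorem for linear Mahler equations with mixed bases}
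\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An irrational solution of a linear Mahler equation in one base has the unit circle as a natural boundary and satisfies no algebraic differential equation. We prove both statements for linear equations relating $f(z^{k_0}),\ldots,f(z^{k_r})$, where the $k_i$ are arbitrary distinct positive integers. In particular, if a Laurent series $f$ is differentially algebraic and not rational, then $1,f(z),f(z^2),f(z^3),\ldots$ are linearly independent over $\C(z)$. The result applies to divide-and-conquer recurrences with several integer ratios.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By a \emph{mixed Mahler equation} we mean an equation
\begin{equation}\label{eq:mixed}
a_0(z)f\left(z^{k_0}\right)+a_1(z)f\left(z^{k_1}\right)+\cdots+a_r(z)f\left(z^{k_r}\right)=b(z),
\end{equation}
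where $1\leq k_0<\cdots<k_r$ are integers, $a_0,\ldots,a_r\in\C[z]\setminus\{0\}$ and $b\in\C[z]$. We call its solutions in $\C((z))$ \emph{mixed Mahler series}. When all the $k_i$ are powers of one integer $p$, these are the classical Mahler functions in base $p$. Other exponents appear whenever a recursion divides its argument by several different integers. This happens for the recurrences of Erd\H{o}s, Hildebrand, Odlyzko, Pudaite and Reznick \cite{EHOPR} and of Akra and Bazzi \cite{AkB}, for the recursively defined sets of Klarner and Rado \cite{KR}, and for partitions into parts with prescribed prime factors.

In one base, the nature of the solutions is known. Rand\'e \cite{Ran} proved that an irrational Mahler function has the unit circle as a natural boundary (see also \cite{BCR}). B\'ezivin \cite{Bez}, in a study of a wider class of functional equations, showed that it satisfies no linear differential equation over $\C(z)$, and Sch\"afke and Singer \cite{SS} gave another proof. It is harder to show that it is \emph{hypertranscendental}, that is, a solution of no algebraic differential equation. A natural boundary is not enough, as $\sum z^{n^2}$ shows. Equations of order one were treated by Moore \cite{Moo}, Mahler \cite{Mah} and Nishioka \cite{Nis}, and equations with a large Galois group by Dreyfus, Hardouin and Roques \cite{DHR} and by Arreche and Singer \cite{AS}. Finally, Adamczewski, Dreyfus and Hardouin \cite{ADH} proved that every irrational Mahler function is hypertranscendental. They put forward the general principle that solutions of linear difference equations ought to be rational or hypertranscendental. Several bases occur in \cite{AB,SS,ADHW}, but there each equation involves only one of them.

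We establish this principle for all equations \eqref{eq:mixed}. To our knowledge, the question was open for equations that mix multiplicatively independent bases. The proof in \cite{ADH} rests on the parametrized Galois theory of Hardouin and Singer \cite{HS}, and so on the fact that the series $f(z^{p^i})$ span a finite dimensional space over $\C(z)$. One relation between $f(z)$, $f(z^2)$ and $f(z^3)$ imposes no such finiteness on the series $f(z^{2^i3^j})$, and there is no linear algebraic group to work with.

We work instead with the differential equation that $f$ is supposed to satisfy. We expand its general formal solution near $f$ in powers of the constants of integration. The coefficients solve the higher variational equations, which are familiar from the study of integrability \cite{MRS,Cas}. Those of order at most $J$ give a finite dimensional space $V_J$ of Laurent series. The differential equation forces the valuations in $V_J$ to be at most polynomial in $J$, whereas \eqref{eq:mixed} allows only $O((\log T)^r)$ valuations below $T$. Hence $V_J=V_{J+1}$ for some $J$. This equality produces linear symmetries which continue $f$ across an arc of the unit circle. A separate argument, using rotations by roots of unity, shows that such a continuation exists only if $f$ is rational. The results of \cite{Ran} and \cite{ADH} are not used.

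The paper is organized as follows. Section \ref{sec:prelim} collects elementary properties of \eqref{eq:mixed} and facts on formal differential equations. Section \ref{sec:boundary} extends Rand\'e's theorem to mixed equations. In Section \ref{sec:local}, we construct the spaces $V_J$ and bound their valuations, using a multiplicity estimate proved in Appendix \ref{sec:mult}. Section \ref{sec:global} gives the continuation criterion. In Section \ref{sec:main}, we combine these results, give applications, and obtain our main theorem.

\medskip

\noindent\textbf{Theorem \ref{thm:main}.} \emph{Let $f\in\C((z))$ be a solution of \eqref{eq:mixed} which is not a rational function. Then $f$ is meromorphic on the open unit disk, has the unit circle as a natural boundary, and is hypertranscendental.}

\section*{Notations}

The open unit disk is $\D$. We put
$$K=\bigcup_{n\geq1}\C\left(z^{1/n}\right),\qquad \cP=\bigcup_{n\geq1}\C\left(\left(z^{1/n}\right)\right),\qquad \theta=z\frac{d}{dz}.$$
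The $z$-adic valuation is $v$. The valuation of a vector is the least valuation of its entries. For $\gamma\in\Q_{>0}$, we let $\sigma_\gamma$ be the automorphism $z^t\mapsto z^{\gamma t}$ of $K$ and $\cP$. It satisfies $\theta\sigma_\gamma=\gamma\sigma_\gamma\theta$.

If $V\subset\cP$, then $K\langle V\rangle$ is the field generated over $K$ by the $\theta^jw$ with $w\in V$ and $j\geq0$. A series $f$ is \emph{differentially algebraic} if $K\langle f\rangle$ has finite transcendence degree $d$ over $K$. In that case $f,\ldots,\theta^{d-1}f$ is a transcendence basis and $K\langle f\rangle=K(f,\ldots,\theta^df)$. A \emph{differential field of finite type} is a $\theta$-stable subfield of $\cP$ which is a finitely generated field extension of $K$.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Mixed Mahler equations}

If $r=0$, the solutions of \eqref{eq:mixed} lie in $K\cap\C((z))=\C(z)$. We therefore assume $r\geq1$, and we put
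$$\lambda=k_1/k_0>1,\qquad \mu=k_{r-1}/k_r<1.$$
If $f$ is a mixed Mahler series, so are $f(z^e)$ for $e\geq1$ and $gf+h$ for $g,h\in\C(z)$.

\begin{defin}
Let $A\subset\Q_{>0}$ be finite. A \emph{relation for $f$ with support in $A$} is an identity
\begin{equation}\label{eq:relation}
f=c+\sum_{\gamma\in A}c_\gamma\,\sigma_\gamma f,\qquad c,c_\gamma\in K.
\end{equation}
\end{defin}

Solving \eqref{eq:mixed} for its last term gives a relation with support in $(0,\mu]$. Solving it for its first term gives a relation with support in $A_1=\{k_1/k_0,\ldots,k_r/k_0\}$. Let $A_h$ be the set of products of $h$ elements of $A_1$. Then
\begin{equation}\label{eq:count}
\#A_h\leq(h+1)^r,\qquad \min A_h=\lambda^h.
\end{equation}

\begin{lem}\label{lem:iterate}
Let $f$ be a solution of \eqref{eq:mixed}. There is $\tau\geq0$ such that, for every $h\geq1$, the series $f$ has a relation with support in $A_h$ whose coefficients lie in $\C(z^{1/k_0^h})$ and satisfy $v(c_\gamma)\geq-\tau\gamma$.
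\end{lem}

\begin{proof}
Choose $\tau\geq0$ such that the coefficients of the relation with support in $A_1$ satisfy $v(c_s)\geq-\tau(\lambda-1)$. To pass from $h$ to $h+1$, replace each $\sigma_\gamma f$ using the image of this first relation under $\sigma_\gamma$. The new coefficients lie in $\C(z^{1/k_0^{h+1}})$. The contribution $c_\gamma\sigma_\gamma(c_s)$ to the coefficient of $\sigma_{\gamma s}f$ has valuation at least $-\tau\gamma-\tau(\lambda-1)\gamma\geq-\tau\gamma s$.
\end{proof}

\begin{lem}\label{lem:merom}
Let $u\in\C((z))^n$ satisfy $u(z^{k_0})=c(z)+\sum_{i=1}^rC_i(z)u(z^{k_i})$, where the vector $c$ and the matrices $C_i$ have entries in $\C(z)$. Then $u$ converges near $0$ and is meromorphic on $\D$.
\end{lem}

\begin{proof}
Subtract from $u$ its terms of degree less than $N$ and divide by $z^N$. This multiplies $C_i$ by $z^{N(k_i-k_0)}$. For $N$ large, we are reduced to the case where $u=\sum_{j\geq0}u_jz^j$ and $C_i(0)=0$. Then $c$ has no pole at $0$. Write $\|\sum g_jz^j\|=\sum|g_j|\rho^j$, where $|\cdot|$ is the sum of the moduli of the entries. Take $\rho\in(0,1)$ so small that $\|c\|<\infty$ and $\sum\|C_i\|\leq1/2$. The sums $S_T=\sum_{j\leq T}|u_j|\rho^{k_0j}$ satisfy $S_T\leq\|c\|+S_T/2$, so $u$ converges near $0$.

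If $u$ is meromorphic for $|z|<\rho$, with $\rho<1$, the equation shows that it is meromorphic for $|z|<\rho^{1/\lambda}$. Repeating this step exhausts $\D$.
\end{proof}

\subsection{Formal solutions of linear differential equations}

We recall some facts from \cite[Chapter 3]{vdPS}. Let $\ell$ be an indeterminate with $\theta\ell=1$, standing for $\log z$, and put
$$R=\cP[\ell],\qquad R_0=\C((z))[\ell].$$
The map $\theta$ is surjective on both rings. We extend $v$ to $R$ by taking the minimum over the coefficients of the powers of $\ell$. This is a valuation, and $v(\theta w)\geq v(w)$.

The universal Picard--Vessiot ring $\cU$ is obtained by adjoining to $R$ the symbols $z^a$, for $a\in\C$, and $e^q$, for $q\in\bigcup_nz^{-1/n}\C[z^{-1/n}]$, with the usual rules of calculation. It is a domain, and the constant field of its fraction field is $\C$. Every system $\theta Y=BY$ of size $n$ over $\cP$ has a fundamental matrix in $\GL_n(\cU)$. We need three further properties.

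\begin{itemize}
\item[(U1)] The ring $\cU$ is graded, with $Rz^ae^q$ in degree $(a\bmod\Q,q)$. The automorphism $\sigma_\gamma$ extends to $\cU$ by $\ell\mapsto\gamma\ell$, $z^a\mapsto z^{\gamma a}$, $e^q\mapsto e^{\sigma_\gamma q}$, and still satisfies $\theta\sigma_\gamma=\gamma\sigma_\gamma\theta$. If $\gamma\neq1$, the only degree fixed by $\sigma_\gamma$ is $0$.
\item[(U2)] If $\sum_{j=0}^dp_j\theta^j$, with $p_j\in\C((z))$ and $p_d\neq0$, has $d$ linearly independent solutions in $R$, then $v(p_j)\geq v(p_d)$ for all $j$. This is Fuchs' criterion.
\item[(U3)] If a fundamental matrix has entries in $R$, its determinant lies in $\cP\setminus\{0\}$. Indeed, the determinant and its leading coefficient in $\ell$ solve the same equation of order one.
\end{itemize}

\subsection{Horizontal derivations}

Let $E$ be a differential field of finite type, with transcendence basis $y=(y_1,\ldots,y_d)$ over $K$. We write $\partial_i$ for the $K$-derivation $\partial/\partial y_i$ of $E$, and $B$ for the matrix $(\partial_j(\theta y_i))_{i,j}$.

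\begin{defin}
We denote by $\fg(E)$ the $\C$-vector space of $K$-derivations $E\to\cU$ which commute with $\theta$. The field $E$ is \emph{regular singular} if all of them take their values in $R$.
\end{defin}

\begin{lem}\label{lem:deriv}
The space $\fg(E)$ has dimension $d$. If $\xi_1,\ldots,\xi_d$ is a basis, then $\Xi=(\xi_j(y_i))_{i,j}$ is a fundamental matrix of $\theta Y=BY$. If $E'\supset E$ is a differential field of finite type, the restriction map $\fg(E')\to\fg(E)$ is surjective.
\end{lem}

\begin{proof}
A $K$-derivation $\xi:E\to\cU$ is determined by the vector $\xi(y)$, which is arbitrary. The commutator $\xi\theta-\theta\xi$ is a $K$-derivation, so it vanishes if and only if $\theta\xi(y)=B\xi(y)$. This gives the first two assertions. Complete $y$ to a transcendence basis of $E'$, of length $d'$. The kernel of the restriction map is the solution space of a system of size $d'-d$, so the image has dimension $d$.
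\end{proof}

\section{The Unit Circle as a Natural Boundary}\label{sec:boundary}

\subsection{Solutions that are meromorphic on the plane}

\begin{lem}\label{lem:plane}
A solution $f$ of \eqref{eq:mixed} which is meromorphic on a disk $|z|<\rho$ with $\rho>1$ is rational.
\end{lem}

\begin{proof}
Solving \eqref{eq:mixed} for its last term, we see that $f$ is meromorphic for $|z|<\rho^{1/\mu}$. Hence it is meromorphic on $\C$.

We first show that $f$ has finitely many poles. Fix $\rho_0>1$ larger than the moduli of the zeros of $a_r$. Let $\Pi$ be the finite set of poles $\alpha$ with $1<|\alpha|\leq\rho_0^{k_r}$. If $e^t$ is a pole of modulus greater than $\rho_0^{k_r}$, then \eqref{eq:mixed} at $z=e^{t/k_r}$ shows that $e^{tk_i/k_r}$ is a pole for some $i<r$. Repeating this, we find a rational number $\gamma\in(0,1)$ with $e^{\gamma t}\in\Pi$.

Let $\beta=e^t$ be such a pole, and apply this to every logarithm $t+2\pi\mathrm{i}n$ of $\beta$. For a given $\alpha\in\Pi$, the equality $e^{\gamma(t+2\pi\mathrm{i}n)}=\alpha$ forces $\gamma=\log|\alpha|/\log|\beta|$. It then confines $n$ to one residue class modulo the denominator of $\gamma$, and this class has density at most $\gamma$. These classes cover $\Z$, so $\log|\beta|\leq\sum_{\alpha\in\Pi}\log|\alpha|$. The poles are therefore bounded.

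Now take $\rho_1\geq\rho_0$ larger than the moduli of all poles, and let $m(\rho)$ be the maximum of $\max(1,|f|)$ on $\rho_1\leq|z|\leq\rho$. By \eqref{eq:mixed}, there is $C$ such that $m(\rho)\leq\rho^Cm(\rho^\mu)$ for all large $\rho$. Iterating gives $m(\rho)=O(\rho^{C/(1-\mu)})$. Thus $f$ is rational.
\end{proof}

\subsection{The mixed analogue of Rand\'e's theorem}

\begin{thm}\label{thm:boundary}
A mixed Mahler series is meromorphic on $\D$. If it extends meromorphically to a neighbourhood of some point of the unit circle, it is rational.
\end{thm}

\begin{proof}
The first assertion follows from Lemma \ref{lem:merom}. Suppose that $f$ extends near $e^{2\pi\mathrm{i}t}$ for all $t$ in an open interval of length $\varepsilon>0$. Choose $h$ with $(h+1)^r\lambda^{-h}<\varepsilon/2$, and put $M=k_0^h$ and $g(z)=f(z^M)$. By Lemma \ref{lem:iterate}, $g$ is a $\C(z)$-linear combination of $1$ and the $f(z^{M\gamma})$, $\gamma\in A_h$. The numbers $M\gamma$ are integers. Let $N>2M/\varepsilon$ be a common multiple of them, and let $\zeta=e^{2\pi\mathrm{i}/N}$.

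Under the rotations $z\mapsto\zeta^jz$, the function $f(z^{M\gamma})$ has at most $N/(M\gamma)$ distinct images. So all the functions $g(\zeta^jz)$ lie in a $\C(z)$-vector space of dimension at most
$$n=1+\sum_{\gamma\in A_h}\frac{N}{M\gamma}.$$
By \eqref{eq:count}, we have $n/N<\varepsilon/M$. Take a nontrivial linear relation between the $g(\zeta^jz)$, $0\leq j\leq n$, and rotate it so that its first nonzero term is the one in $g(z)$. We obtain
$$g(z)=\sum_{j=1}^np_j(z)\,g(\zeta^jz),\qquad p_j\in\C(z).$$

Let $G$ be the set of real $t$ such that $g$ extends meromorphically near $e^{2\pi\mathrm{i}t}$. If $t+1/N,\ldots,t+n/N$ belong to $G$, then so does $t$. Consequently, if $G$ contains an interval $(\alpha,\beta)$ of length greater than $n/N$, it contains $(\alpha-1/N,\beta)$. Now $G$ is periodic and contains an interval of length $\varepsilon/M$, so $G=\mathbb{R}$. Thus $f$ extends near every point of the circle, and Lemma \ref{lem:plane} applies.
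\end{proof}

\section{Local Deformations of Differentially Algebraic Series}\label{sec:local}

Mahler equations play no role in this section or in the next one.

\subsection{The universal deformation}

Let $\Lambda$ be a ring of formal power series over $\C$ in finitely many variables, or a nonzero finite dimensional quotient of such a ring. Let $\fm$ be its maximal ideal, and put $\cU_\Lambda=\varprojlim\cU\otimes_\C\Lambda/\fm^j$. The operators $\theta$ and $\sigma_\gamma$ act on $\cU_\Lambda$ through the first factor. The kernel of $\theta$ is $\Lambda$.

\begin{defin}
A \emph{deformation of $E$ over $\Lambda$} is a $K$-algebra morphism $E\to\cU_\Lambda$ which commutes with $\theta$ and reduces to the inclusion $E\subset\cU$ modulo $\fm$.
\end{defin}

\begin{prop}\label{prop:universal}
Let $E$ be regular singular, let $y$ and $\Xi$ be as in Lemma \ref{lem:deriv}, and let $x=(x_1,\ldots,x_d)$ be indeterminates. There is a deformation $\iota:E\to R[[x]]$ of the form
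\begin{equation}\label{eq:taylor}
\iota(g)=\sum_{\alpha\in\mathbb{N}^d}\frac{\partial^\alpha g}{\alpha!}\,\eta^\alpha,
\end{equation}
where $\eta=\Xi x+\cdots\in R[[x]]^d$, with the following properties.
\begin{itemize}
\item[(i)] Every deformation of $E$ over $\Lambda$ is obtained from $\iota$ by a substitution $x\mapsto X$ with $X\in\fm^{\oplus d}$.
\item[(ii)] If $E'\supset E$ is regular singular, then $\iota$ extends to a deformation of $E'$ over $\C[[x]]$.
\end{itemize}
\end{prop}

\begin{proof}
The extension $E/K(y)$ is separable and algebraic. Hence a $K$-algebra morphism $\varphi:E\to\cU_\Lambda$ lifting the inclusion is determined by $\eta=\varphi(y)-y$ and is given by the right side of \eqref{eq:taylor}. Any vector $\eta$ which vanishes modulo $\fm$ can occur. The map $\varphi\theta-\theta\varphi$ is a derivation along $\varphi$ which is zero on $K$. So $\varphi$ is a deformation if and only if
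\begin{equation}\label{eq:eta}
\theta\eta=G(\eta):=\sum_{\alpha\neq0}\frac{\partial^\alpha(\theta y)}{\alpha!}\,\eta^\alpha=B\eta+\cdots.
\end{equation}

By (U3), $\Xi\in\GL_d(R)$, so $\theta-B=\Xi\,\theta\,\Xi^{-1}$ is surjective on $R^d$. For $\eta=\sum\eta_\alpha x^\alpha$, equation \eqref{eq:eta} says that $(\theta-B)\eta_\alpha$ is a given polynomial, with coefficients in $E$, in the $\eta_\beta$ with $|\beta|<|\alpha|$. Starting from $\Xi x$, we solve it degree by degree. This defines $\eta(x)$ and $\iota$.

(i) Let $\widetilde\eta$ solve \eqref{eq:eta} in $\cU_\Lambda$ and vanish modulo $\fm$. By the formal inverse function theorem, $\widetilde\eta=\eta(X)$ for a vector $X$ over $\cU_\Lambda$ which vanishes modulo $\fm$. The chain rule gives $\theta\widetilde\eta=G(\widetilde\eta)+\frac{\partial\eta}{\partial x}(X)\,\theta X$. The Jacobian matrix is invertible, so $\theta X=0$ and $X$ has entries in $\fm$.

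(ii) Complete $y$ to a transcendence basis of $E'$, and let $\iota':E'\to R[[x']]$ be the deformation constructed as above. By (i), $\iota'(y)-y=\eta(X)$ with $X\in\C[[x']]^d$. The linear part of the left side consists of $d$ rows of an invertible matrix, so the linear part of $X$ has rank $d$. Hence there is a formal map $S$ with $S(0)=0$ and $X(S(x))=x$. Substituting $x'=S(x)$ in $\iota'$ gives the extension.
\end{proof}

\subsection{The variation spaces}

Until the end of Section \ref{sec:local}, $f\in\C((z))$ is differentially algebraic and transcendental, and $F=K\langle f\rangle$ is regular singular. We take $y_i=\theta^{i-1}f$ for $1\leq i\leq d$, and write
$$\Phi=\iota(f)=\sum_\alpha f_\alpha x^\alpha,\qquad f_0=f.$$
The entries of $\eta$ are then the series $\theta^{i-1}(\Phi-f)$.

\begin{defin}
For $J\geq1$, let $U_J\subset R$ be the $\C$-span of the $f_\alpha$ with $1\leq|\alpha|\leq J$. The \emph{variation space} $V_J\subset\cP$ is the $\C$-span of the coefficients of the powers of $\ell$ in the elements of $U_J$.
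\end{defin}

The spaces $V_J$ are nonzero, finite dimensional and increasing.

\begin{lem}\label{lem:variation}
Put $n=\binom{J+d}{d}$.
\begin{itemize}
\item[(i)] We have $V_J=\{w|_{\ell=0}\mid w\in U_J\}\subset\sum_{i<n}\ell^iU_J$.
\item[(ii)] The elements of $V_J$ are differentially algebraic.
\item[(iii)] If $E=K\langle f,V_J\rangle$ and $\xi\in\fg(E)$, then $\xi(\C f+V_J)\subset V_{J+1}[\ell]$.
\end{itemize}
\end{lem}

\begin{proof}
(i) For $c\in\C$, the substitution $\ell\mapsto\ell+c$ turns $\iota$ into another deformation. By Proposition \ref{prop:universal}(i), it preserves $U_J$. Hence $\partial/\partial\ell$ preserves $U_J$, which gives the equality. This operator is nilpotent on $U_J$, and $\dim U_J<n$. The inclusion now follows from the formula $w|_{\ell=0}=\sum_i\frac{(-\ell)^i}{i!}\frac{\partial^iw}{\partial\ell^i}$.

(ii) By \eqref{eq:eta}, the field generated over $F$ by $\ell$ and the entries of the $\eta_\alpha$, $|\alpha|\leq J$, is stable under $\theta$. It has finite transcendence degree and contains $V_J$.

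(iii) Extend $\xi$ to $E[\ell]$ by $\xi(\ell)=0$. It still commutes with $\theta$. Modulo $(x)^{J+1}$, the values of $\iota$ have coefficients in $E[\ell]$. Thus $(1+\epsilon\xi)\circ\iota$ is a deformation of $F$ over $\Lambda=\C[x,\epsilon]/((x)^{J+1},\epsilon^2)$. Since $\fm^{J+2}=0$, Proposition \ref{prop:universal}(i) gives $X\in\fm^{\oplus d}$ such that
$$\Phi+\epsilon\,\xi(\Phi)=f+\sum_{1\leq|\alpha|\leq J+1}f_\alpha X^\alpha\quad\text{in }\cU_\Lambda.$$
Comparing the coefficients of $\epsilon x^\beta$, we get $\xi(f_\beta)\in U_{J+1}$ for $0\leq|\beta|\leq J$. We conclude by (i).
\end{proof}

\subsection{An upper bound for the valuations}

\begin{defin}
The series $f$ is \emph{normalized} if $f\in\C[[z]]$, if $\xi(f)\in R_0$ for all $\xi\in\fg(F)$, and if some $P\in\C[z,Y_0,\ldots,Y_d]$ vanishes at $(z,f,\ldots,\theta^df)$ while the value of $\partial P/\partial Y_d$ at this point is a unit of $\C[[z]]$.
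\end{defin}

The next reduction is the usual one in the study of formal solutions; compare \cite{Mal}.

\begin{lem}\label{lem:normal}
There are integers $e\geq1$ and $N$, and a Laurent polynomial $p$, such that $z^{-N}(f(z^e)-p)$ is normalized.
\end{lem}

\begin{proof}
We have $\fg(\sigma_eF)=\sigma_e\fg(F)\sigma_e^{-1}$. After replacing $f$ by a suitable $z^kf(z^e)$, we may therefore assume the first two conditions. Let $P$ be an irreducible polynomial vanishing at $(z,f,\ldots,\theta^df)$, and let $p_j$ be the value of $\partial P/\partial Y_j$ there. Then $p_d\neq0$. The operator $\sum p_j\theta^j$ kills the $d$-dimensional space $\{\xi(f)\mid\xi\in\fg(F)\}$. By (U2), $v(p_j)\geq m:=v(p_d)$ for all $j$.

Take $N>m$ and write $f=p+z^Ng$ with $p\in\C[z]$ and $g\in\C[[z]]$. In $P$, make the substitution
$$Y_j\mapsto\theta^jp+z^N\sum_{i\leq j}\binom{j}{i}N^{j-i}Y_i.$$
The resulting polynomial vanishes at $(z,g,\ldots,\theta^dg)$. Its terms of degree at least two in $Y$ are divisible by $z^{2N}$. Its linear terms are divisible by $z^{N+m}$, and the coefficient of $Y_d$ has valuation exactly $N+m$. Hence the term of degree zero is also divisible by $z^{N+m}$. Dividing by $z^{N+m}$ shows that $g$ is normalized.
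\end{proof}

Suppose that $f$ is normalized, and let $p_d$ be the unit in the definition. Implicit differentiation of $P$ shows that the ring
$$\cA=\C\left[z,f,\theta f,\ldots,\theta^df,1/p_d\right]\subset\C[[z]]$$
is stable under $\theta$ and the $\partial_i$. Each of these derivations raises the degree in the listed generators by at most a constant. Moreover, $\Xi\in\GL_d(R_0)$, and the series $G$ of \eqref{eq:eta} has coefficients in $\cA$. We can therefore construct $\iota$ with $\Phi\in R_0[[x]]$, and we always do so. Then $V_J\subset\C((z))$.

\begin{prop}\label{prop:upper}
Assume that $f$ is normalized and that there is $C_0\geq0$ with $v(f_\alpha)\geq-C_0$ for all $\alpha$. Then there is $C$ such that $v(w)\leq(J+1)^C$ for all $J\geq1$ and all nonzero $w\in V_J$.
\end{prop}

\begin{proof}
We write $\operatorname{poly}(J)$ for a nonnegative quantity bounded by a fixed power of $J+1$. Let $n=\binom{J+d}{d}$ and $\Lambda=\C[t,x]/(t^n,(x)^{J+1})$, so that $\dim\Lambda=n^2$. Consider
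$$\Psi=e^{t\ell}\,\Phi\in R_0\otimes\Lambda.$$
Its coefficients in the monomial basis are the $\ell^if_\alpha/i!$ with $i<n$ and $|\alpha|\leq J$. Let $W$ be their $\C$-span. It contains $V_J$ by Lemma \ref{lem:variation}(i), and its elements have valuation at least $-C_0$.

We use a second basis of $R_0\otimes\Lambda$, namely
$$b_{i,\alpha}=e^{t\ell}\,t^i\eta^\alpha\qquad(i<n,\ |\alpha|\leq J).$$
The matrix of this family in the monomial basis has entries of valuation at least $-C_0J$. It is block triangular, and its diagonal blocks are symmetric powers of $\Xi$. So its determinant is a power of $\det\Xi$ with exponent at most $Jn^2$. Hence the family is indeed an $R_0$-basis. By Cramer's rule, the coordinates of any element of $1\otimes\Lambda$ in this basis have valuation at least $-\operatorname{poly}(J)$.

By \eqref{eq:taylor},
$$\theta^j\Psi=e^{t\ell}(\theta+t)^j\Phi=\sum_{i,\alpha}\binom{j}{i}\frac{\partial^\alpha\theta^{j-i}f}{\alpha!}\,b_{i,\alpha},$$
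where the terms with $i>j$ are omitted. These coordinates lie in $\cA$ and have degree $O(j+J)$ in its generators. Let $m\leq n^2$ be the least integer such that $\Psi,\ldots,\theta^m\Psi$ are linearly dependent over the fraction field of $\cA$. The coordinate matrix of $\Psi,\ldots,\theta^{m-1}\Psi$ has a nonzero minor $\Delta\in\cA$ of size $m$. Its degree is at most $\operatorname{poly}(J)$. Proposition \ref{prop:mult}, applied to the generators of $\cA$, gives
$$v(\Delta)\leq\operatorname{poly}(J).$$

All elements of $W$ satisfy a common linear differential equation of order $m$, so $m':=\dim W\leq m$. Complete $w_1=w$ to a basis $w_1,\ldots,w_{m'}$ of $W$, and write $\Psi=\sum w_i\otimes e_i$ with $e_i\in\Lambda$. Every $\theta^j\Psi$ lies in the $R_0$-span of the $e_i$. Since $\Delta\neq0$, we get $m'=m$, and
$$\Psi\wedge\theta\Psi\wedge\cdots\wedge\theta^{m-1}\Psi=\det\left(\theta^{j-1}w_i\right)_{1\leq i,j\leq m}\cdot e_1\wedge\cdots\wedge e_m.$$
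Compare the coordinate of both sides that corresponds to $\Delta$. The coordinate of $e_1\wedge\cdots\wedge e_m$ has valuation at least $-\operatorname{poly}(J)$. So the Wronskian has valuation at most $\operatorname{poly}(J)$. On the other hand, its valuation is at least $v(w)-(m-1)C_0$. The bound follows.
\end{proof}

\section{Global Continuation}\label{sec:global}

We now show that a finite dimensional space which is stable under the horizontal derivations cannot have a natural boundary. As in Lie's method, we use symmetries to obtain all local solutions from finitely many of them. Here the symmetries are linear, so they create no singularities.

\begin{prop}\label{prop:continuation}
Let $V\subset\C((z))$ be a finite dimensional space of differentially algebraic series which are meromorphic on $\D$. Assume that $\xi(V)\subset V[\ell]$ for all $\xi\in\fg(K\langle V\rangle)$. Then the elements of $V$ extend holomorphically to a neighbourhood of some point of the unit circle.
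\end{prop}

\begin{proof}
Let $u$ be a column vector whose $k$ entries form a basis of $V$. Choose $N\geq1$ such that
\begin{equation}\label{eq:ode}
\theta^Nu=H\left(z,u,\ldots,\theta^{N-1}u\right)
\end{equation}
for a vector $H$ of rational functions whose denominators are nonzero at this argument. For a vector function $w$, put $\jet w=(w,\theta w,\ldots,\theta^Nw)$. Let $Z\subset\C\times\C^{k(N+1)}$ be the irreducible variety defined by the algebraic relations of $(z,\jet u)$. Its function field $E_0=\C(z,\jet u)$ is stable under $\theta$, so $\theta$ is a rational vector field on $Z$.

\emph{Step 1: the symmetries.} Let $\xi_1,\ldots,\xi_d$ be a basis of $\fg(K\langle V\rangle)$. By assumption, $\xi_j(u)=M_j(\ell)u$ for a matrix $M_j$ over $\C[\ell]$. For a matrix function $M(\ell)$, Leibniz' rule defines a block matrix $\widehat M(\ell)$ with $\jet(Mw)=\widehat M\jet w$. The map $M\mapsto\widehat M$ respects sums, products and exponentials. We have $\xi_j(\jet u)=\widehat M_j(\ell)\jet u$.

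For $c\in\C$, setting $\ell=c$ in $\xi_j$ gives a $\C(z)$-derivation $\xi_j^c$ of $E_0$. It follows that the linear vector field $\widehat M_j(c)$ preserves the ideal of $Z$. So its flow $\exp(s\widehat M_j(c))$ preserves each fibre of $z:Z\to\C$, for all $s\in\C$. Consider a finite product
\begin{equation}\label{eq:g}
g(z)=\prod_i\exp\left(s_iM_{j_i}(\log z)\right),\qquad s_i\in\C,
\end{equation}
on a disk $\Omega\subset\C\setminus\{0\}$ with a fixed branch of $\log z$. If $w$ is holomorphic on $\Omega$ and $(z,\jet w)$ lies in $Z$, then the same is true of $gw$.

\emph{Step 2: a good open subset.} Let $y\in E_0^d$ be a transcendence basis over $\C(z)$. By Lemma \ref{lem:deriv} and (U3), $\det(\xi_j^c(y_i))$ is a nonzero element of $E_0$ which does not depend on $c$. Hence there is a dense smooth Zariski open subset $Z^\circ\subset Z$ such that:
\begin{itemize}
\item $z$ and the denominators of $H$ do not vanish on $Z^\circ$, and $\theta$ is regular on $Z^\circ$;
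\item the map $z:Z^\circ\to\C$ is smooth, and for every $c$ the fields $\xi_j^c$ span the tangent spaces of its fibres;
\item this map factors as $Z^\circ\to\mathcal{C}\to\C\setminus\Sigma$, where $\Sigma$ is finite, the second map is a finite unramified covering, and the first has nonempty irreducible fibres.
\end{itemize}
For the last point, take for $\mathcal{C}$ a curve whose function field is the algebraic closure of $\C(z)$ in $E_0$. The generic fibre over $\mathcal{C}$ is geometrically irreducible, so it suffices to enlarge $\Sigma$.

\emph{Step 3: the continuation.} Fix $z_0\notin\Sigma$ with $|z_0|=1$. Above each point of $\mathcal{C}$ over $z_0$, choose a point of $Z^\circ$. The integral curves of $\theta$ through these finitely many points have the form $z\mapsto(z,\jet w(z))$, with $w$ holomorphic on a common small disk $\Omega$ centred at $z_0$. They project onto all the sheets of $\mathcal{C}$ over $\Omega$. So they meet every connected component of every fibre of $Z^\circ$ over $\Omega$.

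A nonzero element of $E_0$ is a nonzero meromorphic function on $\D$. We can therefore choose $z_1\in\Omega\cap\D$ such that $u$ is holomorphic at $z_1$ and $(z_1,\jet u(z_1))\in Z^\circ$. Let $w$ be the chosen solution for which $(z_1,\jet w(z_1))$ lies in the same component of the fibre of $Z^\circ$.

By Step 2, the orbits of the group generated by the $\exp(s\widehat M_j(\log z_1))$ meet this fibre in open sets. Each component thus lies in a single orbit. Hence $\jet(gw)(z_1)=\jet u(z_1)$ for some product \eqref{eq:g}. By Step 1, both $gw$ and $u$ solve \eqref{eq:ode} near $z_1$, and $H$ is holomorphic at their common initial value. So $u=gw$ near $z_1$, and therefore on the connected set $\Omega\cap\D$. The function $gw$ is the required extension to $\Omega$.
\end{proof}

\section{Hypertranscendence of Mixed Mahler Series}\label{sec:main}

\subsection{The variation spaces of a mixed Mahler series}

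In this subsection, $f$ is a transcendental and differentially algebraic solution of \eqref{eq:mixed}, and $F=K\langle f\rangle$. The first lemma adapts the comparison of formal solutions used for linear systems in \cite{SS}.

\begin{lem}\label{lem:regular}
For every finite set $A\subset\Q_{>0}$, the field $F_A=K\langle f,\sigma_\gamma f\ (\gamma\in A)\rangle$ is regular singular.
\end{lem}

\begin{proof}
If $\xi\in\fg(F_A)$ and $\gamma\in A$, then $\xi_\gamma=\sigma_\gamma^{-1}\xi\sigma_\gamma$ defines an element of $\fg(F)$. It is therefore enough to treat $F$ itself.

Let $\mathcal{E}$ be the set of nonzero degrees, in the sense of (U1), which occur in some $\xi(f)$ with $\xi\in\fg(F)$. It is finite. Suppose that $\kappa\in\mathcal{E}$ occurs in $\xi(f)$. Extend $\xi$ to $F_{A_1}$ by Lemma \ref{lem:deriv}, and apply it to the relation with support in $A_1$:
$$\xi(f)=\sum_{s\in A_1}c_s\,\sigma_s\left(\xi_s(f)\right).$$
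Thus $\kappa=\sigma_s\kappa'$ for some $s>1$ and some $\kappa'\in\mathcal{E}$. Repeating this inside the finite set $\mathcal{E}$, we find an element fixed by some $\sigma_\gamma$ with $\gamma>1$. This contradicts (U1). So $\mathcal{E}$ is empty. Every $\xi\in\fg(F)$ then maps $f$, and hence $F$, into $R$.
\end{proof}

Section \ref{sec:local} now applies to $f$.

\begin{lem}\label{lem:reproduce}
For every relation \eqref{eq:relation} and every $J\geq1$,
$$V_J\subset\sum_{\gamma\in A}c_\gamma\,\sigma_\gamma(V_J).$$
\end{lem}

\begin{proof}
By Lemma \ref{lem:regular} and Proposition \ref{prop:universal}(ii), $\iota$ extends to a deformation $\varphi$ of $F_A$ over $\C[[x]]$. For $\gamma\in A$, the map $\sigma_\gamma^{-1}\varphi\sigma_\gamma$ is a deformation of $F$. By Proposition \ref{prop:universal}(i), it sends $f$ to $\Phi(X_\gamma)$, where $X_\gamma\in\C[[x]]^d$ has no constant term. Applying $\varphi$ to \eqref{eq:relation}, we get
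$$\Phi=c+\sum_{\gamma\in A}c_\gamma\,\sigma_\gamma\left(\Phi(X_\gamma)\right).$$
For $1\leq|\alpha|\leq J$, the coefficient of $x^\alpha$ in $\Phi(X_\gamma)$ lies in $U_J$. Hence $U_J\subset\sum c_\gamma\sigma_\gamma(U_J)$. Now set $\ell=0$, which commutes with $\sigma_\gamma$, and use Lemma \ref{lem:variation}(i).
\end{proof}

\begin{prop}\label{prop:stable}
If $f$ is normalized, then $V_J=V_{J+1}$ for some $J\geq1$.
\end{prop}

\begin{proof}
We first bound the valuations from below. Take a relation with support in $(0,\mu]$, and choose $C'\geq0$ such that its coefficients have valuation at least $-C'$. Let $-m$ be the least valuation in $V_J$. If $m>0$, Lemma \ref{lem:reproduce} gives $-m\geq-C'-\mu m$. So all valuations in $V_J$ are at least $-C_0$, where $C_0=C'/(1-\mu)$ does not depend on $J$. In particular, Proposition \ref{prop:upper} applies. Let $C$ be the constant that it provides.

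Let $\tau$ be as in Lemma \ref{lem:iterate}. Write $V_J=V'\oplus V''$, where $V'$ consists of the elements of valuation at least $\tau+1$. Since $V_J\subset\C((z))$, we have $\dim V''\leq C_1:=C_0+\tau+2$.

Apply Lemma \ref{lem:reproduce} to the relation with support in $A_h$. The elements of $c_\gamma\sigma_\gamma(V')$ have valuation at least $\gamma\geq\lambda^h$. So, modulo the series of valuation at least $\lambda^h$, the space $V_J$ is contained in $\sum_{\gamma\in A_h}c_\gamma\sigma_\gamma(V'')$. By \eqref{eq:count}, the latter space has dimension at most $C_1(h+1)^r$.

Take the least $h\geq1$ with $\lambda^h>(J+1)^C$. No nonzero element of $V_J$ has valuation $\lambda^h$ or more. Therefore
$$\dim V_J\leq C_1(h+1)^r=O\left((\log J)^r\right)\qquad(J\to\infty).$$
If all the inclusions $V_J\subset V_{J+1}$ were strict, we would have $\dim V_J\geq J$ for all $J$, which is impossible.
\end{proof}

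\subsection{The hypertranscendence theorem}

\begin{thm}\label{thm:main}
Let $f\in\C((z))$ be a solution of \eqref{eq:mixed} which is not a rational function. Then $f$ is meromorphic on the open unit disk, has the unit circle as a natural boundary, and is hypertranscendental.
\end{thm}

\begin{proof}
The first two assertions are Theorem \ref{thm:boundary}. They imply that $f$ is transcendental. Suppose that it is differentially algebraic. By Lemmas \ref{lem:regular} and \ref{lem:normal}, we may replace it by a normalized series, which is again an irrational and differentially algebraic mixed Mahler series.

Choose $J$ as in Proposition \ref{prop:stable}, and put $V=\C f+V_J$. By Lemma \ref{lem:variation}, the elements of $V$ are differentially algebraic, and $\xi(V)\subset V[\ell]$ for all $\xi\in\fg(K\langle V\rangle)$. Apply $\sigma_{k_0}$ to the relation with support in $A_1$ and to the corresponding inclusion of Lemma \ref{lem:reproduce}. This shows that a basis of $V$ satisfies a system as in Lemma \ref{lem:merom}. So the elements of $V$ are meromorphic on $\D$.

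By Proposition \ref{prop:continuation}, $f$ extends near a point of the unit circle. By Theorem \ref{thm:boundary}, it is rational, a contradiction.
\end{proof}

An equivalent form of the last assertion is the following.

\begin{cor}
If $f\in\C((z))$ is differentially algebraic and not rational, then the series $1,f(z),f(z^2),f(z^3),\ldots$ are linearly independent over $\C(z)$.
\end{cor}

\subsection{Systems and recurrences}

\begin{cor}
Let $u\in\C((z))^n$ satisfy $u(z)=c(z)+\sum_{k\in S}C_k(z)u(z^k)$, where $S$ is a finite nonempty set of integers $k\geq2$, and $c$ and the $C_k$ have entries in $\C(z)$. Then each entry of $u$ is rational, or is hypertranscendental with the unit circle as a natural boundary.
\end{cor}

\begin{proof}
Identify the subgroup of $\Q_{>0}$ generated by $S$ with $\Z^m$, $m\geq1$, and let $\Gamma$ be a cube with $h^m$ points in it. The set $\Gamma'=\Gamma S\setminus\Gamma$ has $O(h^{m-1})$ elements. By descending induction on the real number $\gamma\in\Gamma$, the entries of $\sigma_\gamma u$ lie in the $K$-span of $1$ and the entries of the $\sigma_{\gamma'}u$, $\gamma'\in\Gamma'$. For large $h$ and each $i$, the series $\sigma_\gamma u_i$, $\gamma\in\Gamma$, are thus linearly dependent over $K$. Replacing $z$ by a suitable power and clearing denominators gives an equation \eqref{eq:mixed} for $u_i$.
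\end{proof}

\begin{cor}
Let $(u_n)_{n\geq0}$ be a complex sequence such that, for all large $n$,
$$u_n=t_n+\sum_{i=1}^mc_i\,u_{\lfloor(n+e_i)/k_i\rfloor},$$
where $c_i\in\C$, the $e_i$ and $k_i\geq2$ are integers, and $\sum t_nz^n$ is rational. Then $f=\sum u_nz^n$ is rational or hypertranscendental.
\end{cor}

\begin{proof}
Up to a Laurent polynomial, the generating series of $u_{\lfloor(n+e)/k\rfloor}$ is $z^{-e}(1+z+\cdots+z^{k-1})f(z^k)$. So $f$ is a mixed Mahler series.
\end{proof}

\begin{ex}
Let $u_n$ count the finite sequences of maps $x\mapsto2x+1$ and $x\mapsto3x+1$ which lead from $1$ to $n$. The support of $(u_n)$ is one of the sets of \cite{KR}. The generating series satisfies
$$f(z)=z+zf(z^2)+zf(z^3).$$
By induction $u_n\leq n$, so $f$ converges on $\D$, and $f(z)\to\infty$ as $z\to1^-$. A pole of order $m\geq1$ at $1$ would force $2^{-m}+3^{-m}=1$. Hence $f$ is not rational, and it is hypertranscendental.
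\end{ex}

\begin{ex}
Let $S$ be a finite nonempty set of primes, and let $g=\prod_n(1-z^n)^{-1}$, where $n$ runs through the positive integers with all prime factors in $S$. This series counts the partitions into such parts. Its logarithmic derivative $f=\theta g/g$ satisfies
$$\Big(\prod_{p\in S}(1-p\sigma_p)\Big)f=\frac{z}{1-z}.$$
Suppose that $f$ is rational. If it has a pole of order $m\geq2$ at $1$, so does the left side. If it has at most a simple pole at $1$, the left side has no pole there. Both cases are impossible. So $f$, and therefore $g$, is hypertranscendental.
\end{ex}

\appendix

\section{A Multiplicity Estimate}\label{sec:mult}

Nesterenko \cite{Nes} proved a sharp estimate of the following kind under a hypothesis on invariant ideals, the $D$-property; see also \cite{Bin}. That hypothesis is not available here, but any polynomial bound suffices, and we give a direct proof of one. The combination of differentiation and elimination goes back to Nesterenko and to Brownawell and Masser \cite{BM}.

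\begin{prop}\label{prop:mult}
Let $y\in\C[[z]]^n$ satisfy $\theta y=p(z,y)$, where $p\in\C[z,Y]^n$ and $Y=(Y_1,\ldots,Y_n)$. There is $C$ such that
$$v(P(z,y))\leq(2+\deg P)^C$$
for every $P\in\C[z,Y]$ with $P(z,y)\neq0$.
\end{prop}

\begin{proof}
Suppose not. For each $\nu\geq1$, there is then $P_\nu$ with $D_\nu^\nu<v(P_\nu(z,y))<\infty$, where $D_\nu=2+\deg P_\nu$. Fix a nonprincipal ultrafilter on the indices $\nu$. The objects chosen below depend on $\nu$, which we omit, and each assertion holds for a set of $\nu$ in the ultrafilter. A sequence in $[0,\infty]$ is \emph{moderate} if it is at most $D^C$ for some fixed $C$, and \emph{large} otherwise.

Let $\fp$ be the set of sequences $Q$ of polynomials of moderate degree such that $v(Q(z,y))$ is large. Then $P\in\fp$. In this proof, $\partial_j=\partial/\partial Y_j$, and $dQ$ is the row $(\partial_1Q,\ldots,\partial_nQ)$. The derivation $\cD=z\,\partial/\partial z+\sum p_j\partial_j$ preserves $\fp$, because $(\cD Q)(z,y)=\theta(Q(z,y))$.

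\emph{Step 1: a zero of $\fp$ close to $y$.} Let $I\subset\{1,\ldots,n\}$ be maximal such that $\fp$ has no nonzero member in $\C[z,Y_I]$. The empty set has this property, so $I$ exists. Considering constant sequences, we see that the $y_i$, $i\in I$, are algebraically independent over $\C(z)$.

For $j\notin I$, choose a nonzero $Q_j\in\fp\cap\C[z,Y_I,Y_j]$. Its number of irreducible factors is moderate, so we may take it irreducible. It involves $Y_j$. The resultant of $Q_j$ and $\partial_jQ_j$ with respect to $Y_j$ is a nonzero element of $\C[z,Y_I]$ of moderate degree, and it lies in the ideal that they generate. Hence $v(\partial_jQ_j(z,y))$ is moderate.

By Hensel's lemma, there is $\widetilde y_j\in\C[[z]]$ such that $Q_j(z,y_I,\widetilde y_j)=0$ and $v(\widetilde y_j-y_j)$ is large. Put $\widetilde y_i=y_i$ for $i\in I$, and let
$$w=\widetilde y-y,\qquad T=v(w).$$
The sequence $T$ is large.

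We claim that $Q(z,\widetilde y)=0$ for all $Q\in\fp$. Let $Z$ be a new variable, and eliminate the $Y_j$, $j\notin I$, from $Z-Q$ by successive resultants with the $Q_j$. We obtain a polynomial $N(z,Y_I,Z)$ of moderate degree with $N(z,y_I,Q(z,\widetilde y))=0$. It is nonzero: up to powers of the leading coefficients of the $Q_j$, it is the product of $Z-Q$ over all tuples of their roots. If $Q(z,\widetilde y)\neq0$, we may divide $N$ by a power of $Z$ and assume $N(z,Y_I,0)\neq0$. Then $N(z,y_I,0)$ is a multiple of $Q(z,\widetilde y)$ in $\C[[z]]$, so its valuation is large. This contradicts the choice of $I$, and the claim follows.

In particular, $P(z,\widetilde y)=0$, so $w\neq0$ and $T$ is finite. Also $(\cD Q_j)(z,\widetilde y)=0$ for $j\notin I$.

\emph{Step 2: the tangent space.} For $j\notin I$, put $a_j=dQ_j(z,\widetilde y)$, and let $\cT\subset\C((z))^n$ be the common kernel of these rows. It has dimension $\#I$. It is spanned by the vectors obtained by applying to $\widetilde y$ the derivations $\partial/\partial y_i$, $i\in I$, of the field $\C(z,\widetilde y)$. Therefore $dQ(z,\widetilde y)$ vanishes on $\cT$ whenever $Q(z,\widetilde y)=0$. This applies to $Q=\cD Q_j$.

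Let $m=\max_{j\notin I}v(\partial_jQ_j(z,\widetilde y))$. It is moderate, so $T>2m$. For $u\in\C((z))^n$, put $\delta(u)=\sup_{t\in\cT}v(u-t)$. We have
\begin{equation}\label{eq:dist}
\delta(u)\leq\min_{j\notin I}v(a_ju)\leq\delta(u)+m.
\end{equation}
The first inequality holds because the $a_j$ have entries in $\C[[z]]$. For the second, take $t\in\cT$ with $t_I=u_I$; then $a_ju=\partial_jQ_j(z,\widetilde y)\,(u_j-t_j)$. Since $w_I=0$, we also get
\begin{equation}\label{eq:distw}
T\leq\delta(w)\leq T+m.
\end{equation}

Let $B=(\partial_jp_i(z,y))_{i,j}$, which does not depend on $\nu$, and let $\nabla=\theta-B$. Subtracting $(\cD Q_j)(z,\widetilde y)=0$ from $\theta(Q_j(z,\widetilde y))=0$ gives $\theta\widetilde y-p(z,\widetilde y)\in\cT$. By Taylor's formula, this vector is congruent to $\nabla w$ modulo $z^{2T}$. Thus
\begin{equation}\label{eq:nablaw}
\delta(\nabla w)\geq2T.
\end{equation}
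Next, we have the identity of rows $d(\cD Q_j)=\cD(dQ_j)+dQ_j\cdot(\partial_kp_i)_{i,k}$. Since $\widetilde y\equiv y$ modulo $z^T$, it gives
$$d(\cD Q_j)(z,\widetilde y)\equiv\theta a_j+a_jB\pmod{z^T}.$$
For $t\in\cT$, the left side kills $t$, and differentiating $a_jt=0$ gives $a_j\nabla t=-(\theta a_j+a_jB)t$. By \eqref{eq:dist},
\begin{equation}\label{eq:nablat}
\delta(\nabla t)\geq v(t)+T-m\qquad(t\in\cT).
\end{equation}

\emph{Step 3: a large eigenvalue.} Let $\cT_0\subset\C^n$ be the space of constant terms of the elements of $\cT\cap\C[[z]]^n$. If $v(u)\geq a$ for an integer $a$, then $\delta(u)>a$ exactly when the coefficient of $z^a$ in $u$ lies in $\cT_0$. For $t\in\cT\cap\C[[z]]^n$, the constant term of $\nabla t$ is $-B(0)t(0)$. So \eqref{eq:nablat} shows that $B(0)$ preserves $\cT_0$.

Put $T'=\delta(w)$ and choose $t\in\cT$ such that $w'=w-t$ has valuation $T'$. Then $v(t)\geq T$, and the leading coefficient $w_0$ of $w'$ does not lie in $\cT_0$. By \eqref{eq:distw}, \eqref{eq:nablaw} and \eqref{eq:nablat},
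$$\delta(\nabla w')\geq2T-m>T'.$$
The coefficient of $z^{T'}$ in $\nabla w'$ is $(T'-B(0))w_0$, which therefore lies in $\cT_0$. Hence $T'$ is an eigenvalue of $B(0)$ acting on $\C^n/\cT_0$. But $B(0)$ is a fixed matrix and $T'$ is large. This is a contradiction.
\end{proof}

\end{document}
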